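\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremn}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\Mbar{\overline{\mathcal M}}
\def\RR{{\mathcal R}}
\def\eps{\varepsilon}
\def\bPsi{{\mathbf \Psi}}
\def\bF{{\mathbf F}}
\def\bP{{\mathbf P}}
\def\bg{{\mathbf g}}
\def\hK{\hat K}

\begin{document}
\title{On the components of the connectedness locus of complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The parameters for which a complex quadratic H\'enon map has a connected Julia set
form the two-dimensional counterpart of the Mandelbrot set.
We prove that this set is disconnected: it has infinitely many components with
non-empty interior, and these accumulate on the whole boundary of the Mandelbrot set.
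Its slices of small non-zero Jacobian are disconnected as well.
\end{abstract}

\section{Introduction and Statement of Results}

The Mandelbrot set $M$ consists of those $c\in\C$ for which the Julia set of
$p_c(x)=x^2+c$ is connected. Douady \& Hubbard \cite{DH} proved in the early 1980s
that $M$ is itself connected. In two variables the role of $p_c$ is played by the
H\'enon maps
$$
H_\mu(x,y)=(x^2+c-by,\ x),\qquad \mu=(c,b)\in\C^2 .
$$
For $b\ne0$ this is an automorphism of $\C^2$ with Jacobian $b$. Let $K^+$ and $K^-$ be
the sets of points with bounded forward and backward orbit, and let
$J_\mu=\partial K^+\cap\partial K^-$ be the Julia set. The {\em connectedness locus}
and its {\em slices} are
$$
\M=\{\mu : b\neq0,\ J_\mu\text{ is connected}\}\cup(M\times\{0\}),
\qquad \M_b=\{c:(c,b)\in\M\}.
$$
Bedford \& Smillie showed that, as in one variable, connectivity is decided by escaping
critical points. Here these are the critical points of the Green function
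$G^+=\lim 2^{-n}\log^+\|H_\mu^n\|$ restricted to $W\setminus K^+$, where $W$ is an
unstable manifold.

\begin{theoremn}[{Connectivity criterion, see \cite[Theorems 0.1, 0.2, 2.1, 7.3]{BS6}}]
Let $0<|b|<1$. If $J_\mu$ is connected, then no unstable manifold of a saddle contains an
escaping critical point. Conversely, $J_\mu$ is connected if, for almost every point with
respect to the measure of maximal entropy, the unstable manifold of that point contains no
escaping critical point.
\end{theoremn}

Some parts of $\M$ are well understood. It contains the small perturbations of
hyperbolic polynomials in $M$, by Hubbard \& Oberste-Vorth \cite{HO} and
Forn{\ae}ss \& Sibony \cite{FS}. Radu \& Tanase \cite{RT} and Yagi \cite{Yagi} treated
parameters near parabolic polynomials. Parameter slices have been drawn by computer, see
\cite{Koch,Ush}. Whether the theorem of Douady \& Hubbard extends to $\M$ has remained
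open. Ishii \cite[Section 7]{list} conjectures that it does not, the evidence being that
$\M\cap\R^2$ is disconnected (work of Arai \& Ishii). This does not decide the matter,
because real components might be joined through non-real parameters.

We prove the conjecture, both for a fixed small Jacobian and in the full parameter space.

\begin{theorem}[Disconnected slices]\label{thm:slices}
For each integer $d$ there is $b_d>0$ such that $\M_b$ has at least $d$ components with
non-empty interior whenever $0<|b|<b_d$.
\end{theorem}

\begin{theorem}[Disconnectedness of the locus]\label{thm:main}
Let $c\in\partial M$. Every neighbourhood of $(c,0)$ in $\C^2$ contains infinitely many
connected components of $\M$, each of which contains an open set of hyperbolic maps and has
closure disjoint from $\{b=0\}$.
\end{theorem}

So $\M$ is disconnected, whether or not the line $b=0$ is counted as part of the family,
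and it is not locally connected at any point of $\partial M\times\{0\}$. The topological type
of $J_\mu$ is constant on a hyperbolic component. Hence there are also infinitely many
hyperbolic components with connected Julia set whose closures contain no one-dimensional map.
Theorem~\ref{thm:slices} is proved in Section~\ref{sec:slices} and Theorem~\ref{thm:main} in
Section~\ref{sec:islands}. No computer assistance is used.

The comb picture below comes from the proof by Bruin \& van Strien \cite{BvS} that isentropes of real
polynomials need not be locally connected. They take a curve of maps with a double critical
point inside one isentrope, and split this point into two. The splitting has no effect in a
periodic window which is wide enough to hold both points. Between the windows it is magnified
by iteration, and the map leaves the isentrope. What remains is a comb.

In our setting the spine of the comb is $M\times\{0\}$, and the splitting is caused by the
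Jacobian. Unstable manifolds cross $x=0$ near $y=\pm\sqrt{-c}$, so the critical value $c$ is
replaced by two clusters near $c\mp b\sqrt{-c}$. Both fit into an attracting basin, but they
cannot travel side by side along a dendrite which spirals. This gives the teeth of the comb,
and Theorem~\ref{thm:slices}. These teeth are still joined through $b=0$, so for
Theorem~\ref{thm:main} we use splitting a second time. The two parameters allow us to put the
two clusters into different parts of one attracting basin. Each cluster is itself split, by an
amount of order $b^2$, and this prevents either of them from getting away.

Several ingredients have antecedents. The clustering of critical points is familiar from real
H\'enon maps \cite{BC}, and Berger \cite{Ber} uses the two parameters to control two folds
independently. Rescaling at a Misiurewicz parameter goes back to \cite{DH2,EE,Tan}.
Lemma~\ref{lem:translates} is in the spirit of the argument of Hubbard \& Schleicher \cite{HS},
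in which a path in parameter space forces an analytic arc in a Julia set.

{\bf Questions:} Our proofs need $|b|$ to be small. Is $\M_b$ disconnected for every $b\ne0$
for which it is non-empty? Can a single slice have infinitely many components? What happens in
higher degree, where there are more clusters than parameters?

\subsection{Notation and classical facts}\label{subsec:facts}

From now on $|c|\le4$, $|b|<1/4$ and $R=5$. We write orbits as
$H_\mu^i(x_0,x_{-1})=(x_i,x_{i-1})$, so that
\begin{equation}\label{eq:rec}
x_{i+1}=x_i^2+c-bx_{i-1}.
\end{equation}
If $|x_i|\ge\max(R,|x_{i-1}|)$ then $|x_{i+1}|\ge3|x_i|$, and for $b\neq 0$ the same holds with
time reversed. Hence an orbit which leaves the bidisc $\{|x|,|y|<R\}$ never returns to it, and
\begin{equation}\label{eq:past}
\text{for orbits in }K^-,\quad |x_i|<R\ \text{ implies }\ |x_j|<R\text{ for all }j\le i .
\end{equation}
The set of $(x,y,\mu)$ with unbounded forward orbit is open, $b=0$ included, and
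$2^{-i}\log|x_i|\to G^+$ locally uniformly on it. For $b=0$, $G^+(x,y)$ is the Green
function of $p_c$ at $x$.

We always work near a parameter $\mu_0=(c_0,0)$ with $c_0\neq0$. Put $p=p_{c_0}$, and let $K$ be
its filled Julia set. Let $q$ be a repelling fixed point of $p$, with multiplier
$\lambda_q=2q$. For $\mu$ near $\mu_0$ it continues to a saddle $(q_\mu,q_\mu)$ of $H_\mu$
with unstable eigenvalue $\lambda_\mu$. The invariant manifolds of this saddle depend
holomorphically on $\mu$, also across $b=0$:
\begin{itemize}
\item The unstable manifold is parametrized by
$\bPsi^q_\mu(\zeta)=(\Psi^q_\mu(\zeta),\Psi^q_\mu(\zeta/\lambda_\mu))$, where
$\Psi^q_\mu(\zeta)=q_\mu+\zeta+\dots$ is entire and
$H_\mu(\bPsi^q_\mu(\zeta))=\bPsi^q_\mu(\lambda_\mu\zeta)$.
We omit the index $\mu$ when $\mu=\mu_0$. Thus
$\Psi^q(\zeta)=\lim p^n(q+\lambda_q^{-n}\zeta)$ is the Poincar\'e function of $p$. It is onto
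$\C$, and its critical values are among the points $p^i(0)$, $i\ge1$.
\item The local stable manifold extends to a forward invariant graph $x=s_\mu(y)$ over
$|y|<R+1$, with $s_\mu\equiv q_\mu$ when $b=0$. We put $\xi^q_\mu(x,y)=x-s_\mu(y)$.
\end{itemize}
An {\em unstable disc} of $H_\mu$ is a map $\bPsi^q_\mu\circ\zeta$, where $\zeta$ is a locally
injective holomorphic function on a disc. Its image under $H_\mu$ is again an unstable disc.

A parameter $c_0$ is {\em Misiurewicz} if $0$ is strictly preperiodic. We need the following
facts about such parameters, see \cite{DH,DH2,McM,Mil}.
\begin{enumerate}
\item[M1] $K$ is a dendrite, $p$ is subhyperbolic, and both fixed points $\alpha,\beta$ are
repelling. Different components of $K\setminus\{a\}$ are separated by a pair of external rays
landing at $a$. One ray lands at $\beta$, and $\ell\ge2$ rays, each of period $\ell$, land at
$\alpha$. The points $\beta,-\alpha,0,\alpha$ lie in this order on an arc in $K$.
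\item[M2] $c_0$ lies in one of the disjoint open wakes attached to the main cardioid.
Throughout this wake both fixed points are repelling, and the closed set $\RR_c$ formed by
$\alpha_c$ and its $\ell$ rays moves continuously with $c$.
\item[M3] If the dynamic ray of some angle lands at $c_0$, then so does the parameter ray of that angle.
\item[M4] (Transversality.) If $p^k(c_0)=q$ is a fixed point with continuation $q_c$, then
$c\mapsto p_c^k(c)-q_c$ has a simple zero at $c_0$.
\end{enumerate}
Finally, we use {\em boundary bumping}: if $Q$ is a compact proper subset of a connected
metric space, then every component of $Q$ meets the boundary of $Q$.

\section{Some lemmas on unstable discs}\label{sec:discs}

The first two lemmas turn the connectivity criterion into a necessary and a sufficient
condition which can be checked for small $b$.

\begin{lemma}\label{lem:limit}
Let $\mu_j=(c_j,b_j)\in\Mbar$ converge to $\mu_0$, with $b_j\ne0$. Let $\gamma_j$ be unstable
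discs of $H_{\mu_j}$ which converge locally uniformly to a map with non-constant first
coordinate $f$. Then all critical values of $f$ lie in $K$. In particular,
$\Mbar\cap\{b=0\}=M\times\{0\}$.
\end{lemma}

\begin{proof}
After a very small change of each $\mu_j$ we may assume that $\mu_j\in\M$. Suppose that
$f'(t_0)=0$ and $f(t_0)\notin K$. Near $t_0$ the functions $G^+\circ\gamma_j$ are positive and
harmonic, and they converge to a non-constant harmonic function with a critical point at $t_0$.
By Hurwitz' theorem, applied to their complex derivatives, they have critical points near $t_0$
for large $j$. This contradicts the connectivity criterion.

If $c_0\notin M$, take $\gamma_j=\bPsi^q_{\mu_j}$ for a repelling fixed point $q$. Since
$\Psi^q$ has a zero and $\Psi^q(\lambda_q\zeta)=\Psi^q(\zeta)^2+c_0$, the point $c_0\notin K$ is
a critical value of $\Psi^q$. So no such sequence $\mu_j$ exists.
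\end{proof}

\begin{lemma}\label{lem:cone}
Let $b\ne0$, and assume that every orbit in $K^-\setminus\operatorname{int}K^+$ satisfies
$|x_ix_{i-1}|\ge2|b|$ for all $i$. Then $J_\mu$ is connected and $H_\mu$ has a dominated
splitting over $J_\mu$.
\end{lemma}

\begin{proof}
Along such an orbit, a non-zero tangent vector $(e_i,e_{i-1})$ evolves by
$e_{i+1}=2x_ie_i-be_{i-1}$. Call it horizontal at time $i$ if $|e_i|\ge|x_{i-1}e_{i-1}|$. In that
case $e_i\neq0$ and
\begin{equation}\label{eq:cone}
\left|\frac{e_{i+1}}{2x_ie_i}-1\right|\le\frac{|b|}{2|x_ix_{i-1}|}\le\frac14 ,
\end{equation}
so $|e_{i+1}|\ge\frac32|x_ie_i|$. The horizontal vectors therefore form a strictly invariant
continuous cone field. On the compact set $J_\mu$ this gives a dominated splitting.

A vector which is not horizontal at time $i$ is not horizontal at any time $j\le i$. Then
$|be_{j-2}|=|2x_{j-1}e_{j-1}-e_j|>|x_{j-1}e_{j-1}|>0$ for all $j\le i$. Two such steps give
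$|e_{j-3}|>2|e_{j-1}|/|b|$, so the vector is expanded in backward time. Vectors tangent to a
Pesin unstable manifold are contracted in backward time, so they are horizontal at all times.

Take such a vector at a point outside $K^+$. Eventually $|x_i|$ grows at least geometrically and
$x_{i+1}=x_i^2(1+O(1/|x_i|))$. By \eqref{eq:cone}, the sequence $2^{-i}e_i/x_i$ has a non-zero
limit. This limit is the value of $2\partial G^+$ on the vector. So there are no escaping
critical points, and the connectivity criterion applies.
\end{proof}

The next lemma describes a long passage near a saddle.

\begin{lemma}\label{lem:passage}
Let $q$ be a repelling fixed point of $p$. Assume that $m_j\to\infty$, that
$m_j|\mu_j-\mu_0|\to0$, and that $z_j\in\{|y|<R\}$ satisfy
$\lambda_q^{m_j}\xi^q_{\mu_j}(z_j)\to\zeta\in\C$. Then
$H_{\mu_j}^{m_j}(z_j)\to\bPsi^q(\zeta)$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_\mu^q$ and $\lambda=\lambda_q$. By invariance of $\{\xi=0\}$, the quotient
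$(\xi\circ H_\mu)/\xi$ is holomorphic in $(x,y,\mu)$. For $\mu=\mu_0$ it equals
$x+q=\lambda+\xi$. Let $L$ be the local inverse at $0$ of $\Psi^q-q$, so that
$L(\xi(\lambda+\xi))=\lambda L(\xi)$. For some $r>0$ we obtain
$$
L\circ\xi\circ H_\mu=\lambda\,(1+O(|\mu-\mu_0|))\,L\circ\xi
\qquad\text{on }\{|\xi|<r,\ |y|<R\}.
$$
Fix $l\ge1$ so large that $|\lambda^{-l}\zeta|$ is much smaller than $r$. Since
$m_j|\mu_j-\mu_0|\to0$, induction shows that for large $j$ the orbit of $z_j$ stays in this
region up to time $m_j-l$, and that the value of $L\circ\xi$ at that time tends to
$\lambda^{-l}\zeta$. So the first coordinate at that time tends to $\Psi^q(\lambda^{-l}\zeta)$,
while the second is bounded. Now apply $H^l_{\mu_j}$.
\end{proof}

As the lemma holds for all sequences, the convergence is uniform when the data range over
compact sets. We also need four explicit unstable discs which cross $x=0$.

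\begin{lemma}\label{lem:leaves}
Let $c_0$ be Misiurewicz. For each of the four solutions $\omega$ of $p^2(\omega)=0$ there is a
holomorphic function $\psi_\omega(x,\mu)$ near $(0,\mu_0)$, with $\psi_\omega(0,\mu_0)=p(\omega)$,
such that $x\mapsto(x,\psi_\omega(x,\mu))$ is an unstable disc of $H_\mu$. Moreover
\begin{equation}\label{eq:split}
\psi_\omega-\psi_{-\omega}=b\left(\frac{\omega}{p(\omega)}+o(1)\right)
\qquad\text{as }(x,\mu)\to(0,\mu_0).
\end{equation}
\end{lemma}

\begin{proof}
Since $0$ is not periodic, $\omega$ and $p(\omega)$ are non-zero and all zeros of $\Psi^\beta$
are simple. Choose $\zeta_\omega$ with $\Psi^\beta(\zeta_\omega/\lambda_\beta^2)=\omega$. Then
$\bPsi^\beta(\zeta_\omega)=(0,p(\omega))$. Solve $\Psi^\beta_\mu(\zeta)=x$ for $\zeta$ near
$\zeta_\omega$, and put $\psi_\omega=\Psi^\beta_\mu(\zeta/\lambda_\mu)$ and
$\chi_\omega=\Psi^\beta_\mu(\zeta/\lambda_\mu^2)$. By \eqref{eq:rec},
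$x=\psi_\omega^2+c-b\chi_\omega$. Hence
$\psi_\omega^2-\psi_{-\omega}^2=b(\chi_\omega-\chi_{-\omega})$, which gives \eqref{eq:split}.
\end{proof}

\section{A lemma on translates of a Julia set}\label{sec:translates}

\begin{definition}
A Misiurewicz parameter is {\em twisted} if $\lambda_\alpha^\ell$ is not a positive real
number, where $\ell$ is the number of rays landing at $\alpha$.
\end{definition}

\begin{lemma}\label{lem:dense}
The twisted parameters whose critical orbit contains $\alpha$ are dense in $\partial M$, and so
are those whose critical orbit contains $\beta$.
\end{lemma}

\begin{proof}
An open set which meets $\partial M$ contains a Misiurewicz parameter, so it meets $\partial M$
inside a wake. There the condition $(2\alpha_c)^\ell\in\R_{>0}$ defines a relatively closed set
of dimension at most one. Every non-empty open subset of $\partial M$ has Hausdorff dimension two
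\cite{Shi}. So our open set contains a disc in the wake which meets $\partial M$ and on which this
condition never holds. On this disc the functions $c\mapsto p_c^n(0)$ do not form a normal
family. By Montel's theorem they cannot omit both of $\pm\alpha_c$, nor both of $\pm\beta_c$.
\end{proof}

In the rest of this section $c_0$ is twisted, and
$$
\hK=(\Psi^\alpha)^{-1}(K).
$$
This closed set satisfies $\lambda_\alpha\hK=\hK$. It is the limit of the magnifications of $K$
at $\alpha$. Two points with a fixed non-zero difference cannot move arbitrarily far together
inside it:

\begin{lemma}\label{lem:translates}
For each $z\ne0$, all components of $\hK\cap(\hK-z)$ are bounded.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_\alpha$, and fix $r>0$ such that $\Psi^\alpha$ is injective on
$\{|\zeta|\le2r\}$. The end of a ray landing at $\alpha$ lifts to a curve $\Gamma(t)$, $t\ge0$, in
$\C\setminus\hK$ with $\Gamma(t+1)=\lambda^{-\ell}\Gamma(t)$. As $c_0$ is twisted, $\Gamma$ winds
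around $0$ infinitely often while tending to it. So $\hK$ contains no straight segment $[0,e]$
with $e\ne0$.

Suppose that $E$ is an unbounded component, and put $z_n=\lambda^{-n}z$. By boundary bumping,
$\lambda^{-n}E$ contains a continuum $E_n\subset\{|\zeta|\le r\}$ joining a point $a_n\to0$ to a
point $e_n$ with $|e_n|=r$. Subcontinua of a dendrite are arcwise connected, so we can take $E_n$
to be an arc with these endpoints. Passing to a subsequence, $e_n\to e$.

Both $E_n$ and $E_n+z_n$ are mapped by $\Psi^\alpha$ onto arcs in $K$, and the distance between
corresponding endpoints tends to $0$. In a dendrite two points are joined by a unique arc, and
its diameter tends to $0$ with their distance. Therefore $E_n$ and $E_n+z_n$ coincide outside
a neighbourhood $U_n$ of $\{0,e\}$, where $U_n$ shrinks to $\{0,e\}$.

Take $y_n\in E_n$ with $|y_n|=r/2$. If $y\in E_n\setminus U_n$, then $y-z_n\in E_n$ and
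$y+z_n\in E_n\cup U_n$. So each of the two progressions $y_n\pm mz_n$, $m=0,1,2,\dots$, stays in
$E_n$ until it enters $U_n$. It does enter $U_n$, because $E_n$ is bounded. In the limit we get a
straight segment in $\hK$ which has an interior point of modulus $r/2$ and both endpoints in
$\{0,e\}$. This segment is $[0,e]$, a contradiction.
\end{proof}

We shall use this in the following form.

\begin{lemma}\label{lem:nocrossing}
Let $S_j$ be continua with base points $s_j$, and let $V_j^1,V_j^2:S_j\to\C$ be continuous.
Assume that $V_j^1(s_j)$ is bounded and that $\max|V_j^1|\to\infty$. For large $\rho$, let
$S_j(\rho)$ be the component of $\{|V^1_j|\le\rho\}$ which contains $s_j$. Then there is no
$z\neq0$ such that, for every large $\rho$,
$$
V_j^2-V_j^1\to z\quad\text{and}\quad \operatorname{dist}(V_j^i,\hK)\to0\ \ (i=1,2)
\qquad\text{uniformly on }S_j(\rho).
$$
\end{lemma}

\begin{proof}
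Suppose there is such a $z$. We may assume that $V_j^1(s_j)\to\zeta$. By boundary bumping, any
Hausdorff limit of the sets $V^1_j(S_j(\rho))$ is a continuum joining $\zeta$ to the circle of
radius $\rho$. It lies in $\hK\cap(\hK-z)$. As $\rho$ is arbitrary, this contradicts
Lemma~\ref{lem:translates}.
\end{proof}

The functions $V_j^i$ will measure how far the tips of two folds are from the stable manifold
of $\alpha$.

\begin{definition}
Let $\mu_j\to\mu_0$. Unstable discs $\gamma_j$ of $H_{\mu_j}$, defined on a fixed disc around $0$
and with values in $\{|y|<R\}$, are called {\em folds} if $\phi_j=\xi^\alpha_{\mu_j}\circ\gamma_j$
converges uniformly to a function $\phi$ with $\phi'(0)=0\ne\phi''(0)$. Then $\phi_j$ has a unique
critical point $t_j\to0$, and $h_j=\phi_j(t_j)$ is the {\em height} of $\gamma_j$.
\end{definition}

Suppose that two sequences of folds satisfy $\phi_j^2-\phi_j^1=\delta_j\kappa_j$, with numbers
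$\delta_j\to0$ and uniformly bounded functions $\kappa_j$. Then their critical points differ by
$O(\delta_j)$, and so
\begin{equation}\label{eq:heights}
h_j^2-h_j^1=\delta_j\kappa_j(t_j^1)+O(\delta_j^2).
\end{equation}

\begin{lemma}\label{lem:fold}
Let $\mu_j\in\Mbar$ with $b_j\ne0$, and let $\gamma_j$ be folds with heights $h_j$. If
$m_j\to\infty$, $m_j|\mu_j-\mu_0|\to0$ and $\lambda_\alpha^{m_j}h_j\to\zeta$, then $\zeta\in\hK$.
\end{lemma}

\begin{proof}
Put $t=t_j+\lambda_\alpha^{-m_j/2}s$. Then
$\lambda_\alpha^{m_j}\phi_j(t)\to\zeta+\frac12\phi''(0)s^2$ uniformly for $|s|<1$. By
Lemma~\ref{lem:passage}, the unstable discs $s\mapsto H_{\mu_j}^{m_j}(\gamma_j(t))$ converge to
$\bPsi^\alpha(\zeta+\frac12\phi''(0)s^2)$. The first coordinate of this limit has the critical
value $\Psi^\alpha(\zeta)$, which lies in $K$ by Lemma~\ref{lem:limit}.
\end{proof}

\section{Slices which are disconnected}\label{sec:slices}

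\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Choose $d$ different wakes, and do the following in each of them. By Lemma~\ref{lem:dense}, the wake
contains a twisted parameter $c_0$ with $p^k(0)=\alpha$ for some $k$. By M3, at least two
parameter rays, whose angles are those of dynamic rays at $c_0$, land at $c_0$. Together with an
equipotential arc they form a Jordan curve $\Gamma$ in the wake, with $\Gamma\cap M=\{c_0\}$.
Parameter rays of intermediate periodic angles land inside $\Gamma$, at roots of hyperbolic
components. So $\Gamma$ surrounds a hyperbolic parameter $c_*\in M$.

For small $r_*>0$ and all $\mu$ near $(c_*,0)$, the set $\{|x|\le r_*,\ |y|\le R\}$ lies in the
basin of an attracting cycle. By \eqref{eq:past}, orbits in $K^-\setminus\operatorname{int}K^+$
then satisfy $|x_i|>r_*$ for all $i$. So Lemma~\ref{lem:cone} shows that $c_*$ is an interior point of
$\M_b$ for small $b$. It remains to show that, for small $b\ne0$, the $d$ points $c_*$ lie in
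different components of $\M_b$.

If not, there are non-zero $b_j\to0$ such that one component of $\M_{b_j}$ contains two given
points $c_*$. It meets the curve $\Gamma$ around the first of them in a point $c_j$, and
$c_j\to c_0$ by Lemma~\ref{lem:limit}. Fix a small $r>0$. By boundary bumping, the closure of the
component contains a continuum $S_j\subset\{|c-c_0|\le r\}$ which joins $c_j$ to the circle
$|c-c_0|=r$.

Let $\eta^2=-c_0$, and take functions $\psi^1,\psi^2$ from Lemma~\ref{lem:leaves} whose values at
$(0,\mu_0)$ are $\eta$ and $-\eta$. As $\mu\to\mu_0$, the discs
$t\mapsto H_\mu^k(t,\psi^i(t,\mu))$ are folds, with $\phi=p^k-\alpha$. Their heights $h^i(\mu)$ are
holomorphic near $\mu_0$, and
$$
h^i(c,b)=h(c)+O(b),\qquad\text{where } h(c)=p_c^k(0)-\alpha_c .
$$
By M4, $|h(c)|$ is comparable to $|c-c_0|$ for $|c-c_0|\le r$. After one iterate the two discs
differ by $b(\psi^1-\psi^2)$ in the first coordinate and agree in the second. So
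\eqref{eq:heights} gives
\begin{equation}\label{eq:first}
h^2-h^1=b\left(2\eta\,(p^{k-1})'(c_0)+o(1)\right)\qquad\text{as }\mu\to\mu_0 ,
\end{equation}
and the constant is non-zero.

{\bf Claim:} $c_j-c_0=O(b_j)$.

Otherwise $b_j=o(c_j-c_0)$ along a subsequence. Choose $m_j=O(\log(1/|c_j-c_0|))$ such that, along
a further subsequence, $\lambda_\alpha^{m_j}h(c_j)$ tends to a small $\zeta\ne0$. Then
$\Psi^\alpha(\zeta)\ne\alpha$, and Lemma~\ref{lem:fold} applied at $(c_j,b_j)$ gives
$\Psi^\alpha(\zeta)\in K$. On the other hand, $c_j$ lies on one of our two parameter rays, hence
on the dynamic ray of $p_{c_j}$ with the same angle. So $p_{c_j}^{k+m_j}(0)\in\RR_{c_j}$. By
Lemma~\ref{lem:passage} applied at $(c_j,0)$, these points converge to $\Psi^\alpha(\zeta)$, which
therefore lies in $\RR_{c_0}$. Since $\RR_{c_0}\cap K=\{\alpha\}$, this proves the claim.

Now choose $m_j=O(\log(1/|b_j|))$ such that $\lambda_\alpha^{m_j}b_j$ has a non-zero limit along a
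subsequence. Put $V_j^i(c)=\lambda_\alpha^{m_j}h^i(c,b_j)$ on $S_j$. By the claim, $V_j^1(c_j)$ is
bounded, and $\max|V_j^1|\to\infty$ because $S_j$ reaches $|c-c_0|=r$. On $\{|V_j^1|\le\rho\}$ we
have $|\mu-\mu_0|=O(b_j)$. So on this set $V_j^2-V_j^1$ tends to a non-zero constant by
\eqref{eq:first}, and $\operatorname{dist}(V_j^i,\hK)\to0$ by Lemma~\ref{lem:fold}. This
contradicts Lemma~\ref{lem:nocrossing}.
\end{proof}

\section{Components which do not reach zero Jacobian}\label{sec:islands}

Theorem~\ref{thm:main} will follow from this local statement.

\begin{theorem}\label{thm:local}
Let $c_0$ be a twisted parameter whose critical orbit contains $\beta$. Then there are compact sets
$Q_n\subset\{b\ne0\}$ converging to $\{\mu_0\}$, and non-empty connected open sets
$O_n\subset Q_n$, such that for all large $n$:
\begin{enumerate}
\item $O_n\subset\M$, and $O_n$ contains an open set of hyperbolic maps;
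\item the component of $\Mbar$ which contains $O_n$ is contained in $Q_n$.
\end{enumerate}
\end{theorem}

{\bf Remark:} The sizes involved are powers of a number $\eps=\eps_n\to0$. The Jacobian, and
with it the distance between the two clusters of critical values, has order $\eps^6$. Each cluster
has size $\eps^{12}$, and lies in a part of the attracting basin whose width has order at least
$\eps^{11}$.

\subsection{Construction of the sets \boldmath$O_n$ and $Q_n$\unboldmath}

\noindent
{\bf Step 1. Construction of a return map.}
Let $p^k(c_0)=\beta$, and write $\lambda=\lambda_\beta$. For $|y|<1$ we have the expansion
$$
\xi^\beta_\mu(H^k_\mu(x,y))=D\,\big((x-c_0)+\tau(c-c_0)+\theta(y)b\big)
+O(|x-c_0|^2+|\mu-\mu_0|^2),
$$
with $\theta$ holomorphic. Here $D=(p^k)'(c_0)\ne0$, and $1+\tau\ne0$ by M4. By
Lemma~\ref{lem:passage}, for $\mu=\mu_0+\lambda^{-n}(C,B)$,
\begin{equation}\label{eq:return}
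H_\mu^{k+n}(c_0+\lambda^{-n}X,\,y)\to\bPsi^\beta\big(D(X+\tau C+\theta(y)B)\big)
\end{equation}
locally uniformly in $(X,C,B)\in\C^3$ and $|y|<1$.

Fix $\omega$ with $p^2(\omega)=0$ and put $\eta=p(\omega)$. The proof of Lemma~\ref{lem:leaves}
provides two different points $\zeta_0=\zeta_\omega$ and $\zeta_1=\zeta_{-\omega}$ at which
$\bPsi^\beta$ equals $(0,\eta)$. Both are simple zeros of $\Psi^\beta$. Let
$\sigma=(\Psi^\beta)'(\zeta_0)$ and $N=k+n+1$. Taking $X=C$ and $B=0$ in \eqref{eq:return},
Hurwitz' theorem gives parameters $c_n$ with
$$
p_{c_n}^{N}(0)=0,\qquad \lambda^n(c_n-c_0)\to\frac{\zeta_0}{D(1+\tau)} .
$$
Choose $\eps=\eps_n$ with $\eps^4=1/(\lambda^nD\sigma)$, and define
$$
\bF_n(X,y,C,B)=H^{N-1}_{(c_n+\eps^4C,\ \eps^4B)}(c_n+\eps^4X,\ y).
$$
Let $F_n$ be its first coordinate. By \eqref{eq:return} and the choice of $c_n$,
\begin{equation}\label{eq:F}
\bF_n\to\bPsi^\beta\Big(\zeta_0+\frac{X+\tau C+\theta(y)B}{\sigma}\Big),
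\qquad F_n(0,y,0,0)=0 .
\end{equation}
Derivatives converge too, so Taylor's formula gives, locally uniformly,
\begin{equation}\label{eq:lin}
\eps^{-2}F_n(\eps^2X,y,\eps^2C,\eps^2B)\to X+\tau C+\theta(y)B .
\end{equation}

\medskip\noindent
{\bf Step 2. Construction of coordinates in which the two clusters move independently.}
We now consider the parameters $\mu=(c_n+\eps^6C,\ \eps^6B)$. In place of $(C,B)$ we use the linear
coordinates $\nu=(u,w)$ given by
$$
u=(1+\tau)C+(\theta(0)-\eta)B,\qquad w=u+2\eta B,
$$
and we write $\mu=\mu_n(\nu)$. For bounded $\nu$,
\begin{equation}\label{eq:sizes}
b=\eps^6B=\eps^6\,\frac{w-u}{2\eta},\qquad |\mu_n(\nu)-\mu_0|=O(\eps^4).
\end{equation}
For independent variables $T,y\in\C$, $|x|<1$ and $\nu\in\C^2$, define $A_n$, $Y_n$ and $\bP_n$ by
\begin{align*}
(\eps^2A_n,\ Y_n)&=\bF_n\big(\eps^2(T+C-By),\ x,\ \eps^2C,\ \eps^2B\big),\\
\bP_n&=\bF_n\big(A_n^2+\eps^2(C-BY_n),\ \eps^2A_n,\ \eps^2C,\ \eps^2B\big).
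\end{align*}
On any compact set these are defined and holomorphic for large $n$. Substitution in the formula for
$H_\mu$ shows that
\begin{equation}\label{eq:two}
H_\mu^N(x,y)=(\eps^2A_n,Y_n)\quad\text{and}\quad H_\mu^{2N}(x,y)=\bP_n
\qquad\text{when }T=\eps^{-6}x^2 .
\end{equation}
By \eqref{eq:F} and \eqref{eq:lin}, locally uniformly in $(T,x,y,\nu)$,
\begin{equation}\label{eq:limits}
Y_n\to\eta,\qquad A_n\to A,\qquad \bP_n\to\bg(A),
\end{equation}
where
$$
A(T,0,y,\nu)=T+u+B(\eta-y),\qquad \bg(z)=\bPsi^\beta(\zeta_0+z^2/\sigma).
$$
In particular $A(T,0,\eta,\nu)=T+u$ and $A(T,0,-\eta,\nu)=T+w$. Let $P_n$ and $g$ be the first
coordinates of $\bP_n$ and $\bg$. The critical values of $g$ lie in the finite set
$\{p^i(0):i\ge0\}$.

\medskip\noindent
{\bf Step 3. Construction of parameters for which both clusters are trapped.}
Choose $w_0\ne0$ with $\zeta_0+w_0^2/\sigma=\zeta_1$. Then $\bg(w_0)=(0,\eta)$ and $g'(w_0)\ne0$.
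Let $Q$ be a closed ball around $(0,w_0)$ which is disjoint from $\{u=w\}$, and put $Q_n=\mu_n(Q)$.
By \eqref{eq:sizes}, $Q_n\subset\{b\neq0\}$ and $Q_n\to\{\mu_0\}$.

Let $\eta_c$ be the square root of $-c$ near $\eta$. The holomorphic maps
\begin{equation}\label{eq:centre}
\nu\mapsto\big(A_n(0,0,\eta_c,\nu),\ P_n(0,0,-\eta_c,\nu)\big)
\end{equation}
converge to $(u,g(w))$, which has a non-degenerate zero at $(0,w_0)$. So they have zeros
$\nu_n^0\to(0,w_0)$. Let $O_n$ be the image under $\mu_n$ of the open ball of radius $|\eps|^5$
around $\nu_n^0$. On this ball the map \eqref{eq:centre} is $O(\eps^5)$.

Let $\mu\in O_n$ with $n$ large. Put $r_+=|\eps|^{9/2}$, $r_-=|\eps|^{11/2}$ and
$$
\Delta_\pm=\{(x,y):\ |x|<r_\pm,\ \ |y\mp\eta_c|<2r_\pm/|\eta|\}.
$$
By \eqref{eq:rec}, $(x_{i-1}-\eta_c)(x_{i-1}+\eta_c)=x_i+bx_{i-2}$, and $b=o(r_-)$. For either
choice of sign we therefore have
\begin{equation}\label{eq:box}
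\left.\begin{array}{c}|x_i|<r_\pm,\quad |x_{i-2}|<R,\\[1mm]
|x_{i-1}\mp\eta_c|\le|x_{i-1}\pm\eta_c|\end{array}\right\}
\ \Longrightarrow\ (x_i,x_{i-1})\in\Delta_\pm .
\end{equation}
By \eqref{eq:limits}, $A_n$ and $P_n$ are Lipschitz on compact sets, uniformly in $n$. We apply
this to \eqref{eq:two}.
\begin{itemize}
\item For a point of $\Delta_+$ we have $T=O(\eps^3)$, and hence $A_n=O(\eps^3)$. So
$x_N=O(\eps^5)$, and $x_{N-1}$ is close to $\eta$.
\item For a point of $\Delta_-$ we have $T=O(\eps^5)$. So $x_{2N}=P_n=O(\eps^5)$, and $x_{2N-1}$ is
close to $\eta$.
\end{itemize}
In both cases the orbit cannot have left the bidisc of radius $R$ in the meantime. Since
$\eps^5=o(r_+)$, \eqref{eq:box} gives $H_\mu^N(\Delta_+)\subset\Delta_+$ and
$H_\mu^{2N}(\Delta_-)\subset\Delta_+$. Thus
\begin{equation}\label{eq:trap}
\Delta_+\cup\Delta_-\subset\operatorname{int}K^+ .
\end{equation}

\medskip\noindent
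{\bf Step 4. Verification of the first assertion of Theorem~\ref{thm:local}.}
Let $\mu\in O_n$ and take an orbit in $K^-\setminus\operatorname{int}K^+$. By \eqref{eq:past},
\eqref{eq:box} and \eqref{eq:trap}, $|x_i|\ge r_-$ for all $i$. Moreover $|x_i|$ and $|x_{i-1}|$
cannot both be less than $|c_0|/4\le\frac12$, since \eqref{eq:rec} and \eqref{eq:past} would then
give $|c|\le|c_0|/2+R|b|$. Hence $|x_ix_{i-1}|\ge r_-|c_0|/4\ge2|b|$ for large $n$. By
Lemma~\ref{lem:cone}, $O_n\subset\M$, and all maps in $O_n$ have a dominated splitting over the
Julia set.

Lyubich \& Peters \cite{LP} proved that a quadratic H\'enon map with $|b|<1/4$, with a dominated
splitting over $J_\mu$ and without parabolic cycles, is hyperbolic. The parameters with a parabolic
cycle lie in countably many algebraic subsets of $\C^2$. These are proper subsets, because for
large $|c|$ the map is a horseshoe. So $O_n$ contains a hyperbolic map, and hyperbolicity is an
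open condition.

\subsection{Proof of Theorems~\ref{thm:local} and \ref{thm:main}}

The second assertion of Theorem~\ref{thm:local} needs two more lemmas. We keep the notation of
Steps 1 and 2.

\begin{lemma}\label{lem:alpha}
Every arc in $K$ has an interior point which is an iterated preimage of $\alpha$.
\end{lemma}

\begin{proof}
It is enough to show that every non-degenerate continuum $E\subset K$ has an iterate which contains
$\alpha$. Exactly one ray lands at $c_0$, since it is a preimage of $\beta$. The two rays at $0$
therefore cut $K$ into two continua $K_0\ni\beta$ and $K_1$, which meet only at $0$ and are mapped
homeomorphically onto $K$. Let $f_i:K\to K_i$ be the inverse branches. By subhyperbolicity, the
diameters of the sets $f_{i_1}\circ\dots\circ f_{i_m}(K)$ tend to $0$ uniformly as $m\to\infty$. So
some iterate of $E$ lies in neither $K_0$ nor $K_1$, and thus contains $0$.

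A later iterate is a non-degenerate continuum containing $\beta$. As $\beta$ is an endpoint of the
dendrite $K$, this iterate contains an initial piece of the arc $[\beta,\alpha]\subset K$. By M1,
$f_0$ maps $[\beta,\alpha]$ onto its subarc $[\beta,-\alpha]$. So the points $f_0^m(\alpha)$ lie on
$[\beta,\alpha]$. They converge to $\beta$, and hence some of them lie in that initial piece.
\end{proof}

\begin{lemma}\label{lem:rigid}
For $n$ in a subsequence, let $S_n\subset Q$ be continua with $\mu_n(S_n)\subset\Mbar$, which
converge to $S$ in the Hausdorff metric. Then $S$ is a point.
\end{lemma}

\begin{proof}
We pass to subsequences without changing notation. It is enough to prove the following.

{\bf Claim:} If $u$ is not constant on $S$, then there are continua $S_n'\subset S_n$ converging to
a set on which $u$ is constant and $w$ is not. The same holds with $u$ and $w$ exchanged.

Indeed, suppose that one coordinate is not constant on $S$. Applying the claim twice gives sets
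$S''\subset S'$ such that this coordinate is constant on $S'$ but not on $S''$, which is absurd.

We prove the claim for $u$, using the two solutions $\pm\omega$ of $p(\omega)=\eta$. The proof for
$w$ is identical, using the two solutions of $p(\omega)=-\eta$. Put $\psi^1=\psi_\omega$ and
$\psi^2=\psi_{-\omega}$. For $\mu=\mu_n(\nu)$ consider the unstable discs
$$
\gamma^i_{n,\nu}(t)=H^{2N}_\mu\big(\eps^3t,\ \psi^i(\eps^3t,\mu)\big)
=\bP_n\big(t^2,\ \eps^3t,\ \psi^i(\eps^3t,\mu),\ \nu\big),\qquad i=1,2 .
$$
By \eqref{eq:limits}, both converge to $\bg(t^2+u)$, uniformly in $\nu\in Q$. So
Lemma~\ref{lem:limit} shows that the continuum $E=\{g(u):\nu\in S\}$ lies in $K$. It is
non-degenerate, so it contains an arc. By Lemma~\ref{lem:alpha}, this arc has an interior point $a$
with $p^l(a)=\alpha$ for some $l\ge1$. By M1, the point $a$ and two rays landing at it form a curve
$\Gamma$ which separates the endpoints of the arc.

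\smallskip
{\em The two heights.}
The critical orbit ends at $\beta$, so it contains no preimage of $\alpha$. Hence there is a small
closed disc $U$ around $a$ which contains no critical value of $g$, and on which $\Xi=p^l-\alpha$ is
univalent. For $\nu\in Q$ with $g(u)\in U$, the discs $H^l_\mu\circ\gamma^i_{n,\nu}$ are folds near
$t=0$, with $\phi(t)=\Xi(g(t^2+u))$. Their heights $h_n^i(\nu)$ are continuous and converge
uniformly to $\Xi(g(u))$.

The two discs differ only in the variable $y$ of $\bP_n$. By \eqref{eq:limits}, the $y$-derivative
of $\xi^\alpha_\mu\circ H^l_\mu\circ\bP_n$ at $(T,x,y)=(0,0,\eta)$ tends to $-B\,(\Xi\circ g)'(u)$.
Combining this with \eqref{eq:split}, \eqref{eq:sizes} and \eqref{eq:heights}, we get, uniformly in
$\nu$,
\begin{equation}\label{eq:second}
h_n^2-h_n^1=\eps^6\big(\kappa(\nu)+o(1)\big),\qquad
\kappa(\nu)=\frac{\omega}{p(\omega)}\Big(\frac{w-u}{2\eta}\Big)^2(\Xi\circ g)'(u)\ne0 .
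\end{equation}

\smallskip
{\em A point of $S_n$ at which the height is $O(\eps^6)$.}
Let $\chi:\C\to[0,1]$ be continuous, equal to $1$ near $a$, and supported in the interior of $U$.
The continuous functions
$$
g_n(\nu)=g(u)+\chi(g(u))\,\big(\Xi^{-1}(h^1_n(\nu))-g(u)\big)
$$
converge to $g(u)$ uniformly on $Q$. So for large $n$ the connected set $g_n(S_n)$ has points on
both sides of $\Gamma$, and there is $\nu_n\in S_n$ with $g_n(\nu_n)\in\Gamma$. We may assume that
$\nu_n\to\nu_*=(u_*,w_*)$. Then $g(u_*)\in K\cap\Gamma=\{a\}$. So for large $n$ the cut-off equals
$1$ at $\nu_n$, and
$$
\alpha+h_n^1(\nu_n)=p^l(g_n(\nu_n))\in\RR_{c_0},\qquad h^1_n(\nu_n)\to0 .
$$
Suppose that $\eps^{-6}h_n^1(\nu_n)\to\infty$ along a subsequence. Choose $m_n\to\infty$ such that
$\lambda_\alpha^{m_n}h_n^1(\nu_n)$ tends to a small $\zeta\ne0$. Then $m_n=O(\log(1/|\eps|))$, so
by \eqref{eq:sizes} and Lemma~\ref{lem:fold} we get $\Psi^\alpha(\zeta)\in K\setminus\{\alpha\}$.
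But $\Psi^\alpha(\zeta)=\lim p^{m_n}(\alpha+h_n^1(\nu_n))$ lies in the closed invariant set
$\RR_{c_0}$, which meets $K$ only at $\alpha$. This contradiction shows that
$h_n^1(\nu_n)=O(\eps^6)$.

\smallskip
{\em Magnification at this point.}
Now choose $m_n=O(\log(1/|\eps|))$ such that $\lambda_\alpha^{m_n}\eps^6\to z_0\ne0$, and put
$V_n^i=\lambda_\alpha^{m_n}h_n^i$. Fix $r>0$ so small that $g$ maps $\{|u-u_*|\le r\}$ injectively
into $U$, and that $S$ has a point with $|u-u_*|>r$. Let $\tilde S_n$ be the component of
$S_n\cap\{|u-u_*|\le r\}$ which contains $\nu_n$. It reaches $|u-u_*|=r$, so the maximum of
$|V_n^1|$ on $\tilde S_n$ tends to $\infty$, whereas $V_n^1(\nu_n)$ is bounded.

Let $\tilde S_n(\rho)$ be as in Lemma~\ref{lem:nocrossing}, with base point $\nu_n$. On this set
$h_n^1\to0$, so $u\to u_*$ uniformly. Both $V_n^i$ are bounded there by \eqref{eq:second}, and
$\operatorname{dist}(V_n^i,\hK)\to0$ uniformly by Lemma~\ref{lem:fold}. Suppose that also
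$w\to w_*$ uniformly on $\tilde S_n(\rho)$, for every large $\rho$. Then \eqref{eq:second} gives
$V_n^2-V_n^1\to z_0\kappa(\nu_*)\ne0$ on these sets, which Lemma~\ref{lem:nocrossing} excludes. So
for some $\rho$, a subsequence of the continua $\tilde S_n(\rho)$ converges to a set on which
$u=u_*$ and $w$ is not constant. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The first assertion was proved in Step 4. Suppose that the second fails for infinitely many $n$. By
boundary bumping, there are then continua $S_n\subset Q$ with $\mu_n(S_n)\subset\Mbar$ which join
$\nu_n^0$ to $\partial Q$. Any Hausdorff limit of these contains the centre of $Q$ and a point of
$\partial Q$, contrary to Lemma~\ref{lem:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dense}, an open neighbourhood of $(c,0)$ contains a point $\mu_0=(c_0,0)$ to which
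Theorem~\ref{thm:local} applies. It then contains $Q_n$ for all large $n$. The component of $\M$
which contains $O_n$ lies in the compact set $Q_n\subset\{b\ne0\}$, and contains an open set of
hyperbolic maps. Since $Q_n\to\{\mu_0\}$, infinitely many of these components are distinct.
\end{proof}

\end{document}
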